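# The vortex filament conjecture for capillary vortex tubes and for conservative weak Euler flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a smooth closed curve, of any knot type, evolve by the binormal flow and remain embedded on an arbitrary compact time interval. We construct classical solutions of the three-dimensional Euler equations with a capillary interface whose vorticity lies on a tube of radius ε that follows the curve throughout the interval. The tube may be filled with fluid of any density or be hollow. No symmetry, analyticity or a priori concentration is assumed. We deduce the vortex filament conjecture for the homogeneous Euler equations in ℝ³, without surface tension, in the class of energy-conserving weak solutions considered by Jerrard and Seis.

## 1. Introduction

Da Rios [4] found formally in 1906 that a vortex tube of radius ε and circulation 2π in an ideal fluid moves by the binormal flow
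$$\partial_t\gamma=\partial_s\gamma\times\partial_s^2\gamma,\qquad|\partial_s\gamma|=1.\tag{1}$$
Here physical time is $t/\lambda$, where $\lambda=\frac12\log(1/\varepsilon)$. Given a solution of (1), the *vortex filament conjecture* asks for Euler flows whose vorticity stays concentrated near it.

### Previous results

The known unconditional results for the Euler equations reduce the problem to two dimensions by symmetry.

- Vortex rings were treated by Fraenkel [13] and by Benedetto, Caglioti and Marchioro [2]. See [6, 15, 16] for leapfrogging and global results. Helices were constructed by Dávila, del Pino, Musso and Wei [5].
- Dekeyser and Van Schaftingen [7] proved the analogous law for the lake equations, which formally contain axisymmetric flow. Hientzsch, Lacave and Miot [17] treated several vortices.
- Meyer and Seis [20] constructed steady circular vortex sheets and hollow rings with surface tension. Gancedo, Hidalgo-Torné and Mengual [14] constructed dissipative weak solutions issuing from a circular filament.

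For general curves, Jerrard and Seis [18] proved a conditional theorem. If a conservative weak solution has nearly minimal energy, and *if* its vorticity stays ε-concentrated near some curve, then that curve follows (1) up to $O(|\log\varepsilon|^{-1/2})$. They left the existence of such solutions open, and remarked that the regime might be too rigid for convex integration.

General curves have been treated for other equations: for Navier–Stokes at small Reynolds number and short times [12], and recently for Gross–Pitaevskii by del Pino, Juneman, Musso and Wei [9]. The latter authors record that the Euler problem remains open.

### Results

Fix a smooth solution $\gamma:[-t_0,T]\times\mathbb T_L\to\mathbb R^3$ of (1), where $\mathbb T_L=\mathbb R/L\mathbb Z$, such that every $\gamma(t)$ is embedded. By local well-posedness of (1), any such solution on $[0,T]$ extends to $[-t_0,T]$ for some $t_0>0$.

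Let $S(t)$ be a moving torus with outer normal $n$, normal velocity $V_n$ and curvature $H=\operatorname{div}_Sn$. The density $\rho$ equals $1$ outside $S$ (side $+$) and $\mu\ge0$ inside (side $-$). The Euler equations with surface tension $\sigma/\varepsilon$ are
$$\begin{aligned}&\rho(\lambda\partial_tu+u\cdot\nabla u)+\nabla P=0,\quad\operatorname{div}u=0,\quad\operatorname{curl}u=0&&\text{off }S,\\&u^\pm\cdot n=\lambda V_n,\qquad P^--P^+=\tfrac\sigma\varepsilon H&&\text{on }S.\end{aligned}\tag{2}$$
For $\mu=1$ this is a vortex sheet in a homogeneous fluid, with the usual regularization that makes vortex sheets well posed [1]. For $\mu=0$ it is a hollow vortex: there is no inner velocity, $P^-$ depends only on $t$, and the enclosed volume is constant.

Write $\delta_\gamma$ for the vector measure $\phi\mapsto\oint_\gamma\phi\cdot dx$. As in [18], the flat norm $\|\cdot\|_F$ is the supremum of the pairing with test fields satisfying $\|\operatorname{curl}\phi\|_\infty\le1$.

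**Theorem 1.** *Let $\mu\ge0$, $\frac13<\sigma<1$ and $l\in\mathbb N$. For all small ε, problem (2) has a classical solution on $[0,T]$ with circulation 2π, of class $C^l$ up to the interface from each side. There are curves $\gamma_\varepsilon(t)$ such that, with constants independent of ε and $t$:*

1. $\|\gamma_\varepsilon-\gamma\|_{C^l([0,T]\times\mathbb T_L)}\le C|\log\varepsilon|^{-1}$.
2. *For a smooth orthonormal normal frame $e_1,e_2$ of γ, the torus $S(t)$ is parametrized by*
$$\gamma_\varepsilon(t,s)+\varepsilon\big(e_1\cos\theta+e_2\sin\theta+O_{C^l}(|\log\varepsilon|^{-1/2})\big).$$
3. $\|\operatorname{curl}(\rho u)-2\pi\delta_{\gamma_\varepsilon(t)}\|_F\le C\varepsilon$ *and* $\frac12\int\rho|u|^2=\pi L|\log\varepsilon|+O(1)$.

**Theorem 2.** *For all small ε there is a weak solution $v\in L^\infty((0,T);L^2(\mathbb R^3))$ of*
$$\lambda\partial_tv+\operatorname{div}(v\otimes v)+\nabla P=0,\qquad\operatorname{div}v=0,$$
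*such that for almost every $t$, with curves $\gamma_\varepsilon$ as in Theorem 1:*

1. *The vorticity is supported within distance $3\varepsilon$ of $\gamma_\varepsilon(t)$.*
2. $\|\operatorname{curl}v(t)-2\pi\delta_{\gamma_\varepsilon(t)}\|_F\le C\varepsilon$.
3. *The energy $\frac12\int|v(t)|^2$ is independent of $t$ and equals $\pi L|\log\varepsilon|+O(1)$.*

In both theorems the vorticity converges to $2\pi\delta_{\gamma(t)}$ in flat norm, uniformly in time, at the rate $|\log\varepsilon|^{-1}$.

The surface energy in Theorem 1 is $O(1)$, and the limiting law depends on neither σ nor μ. The condition on σ says that the Weber number $1/\sigma$ lies between 1 and 3. This is the range in which a straight tube is energetically stable; see (22). We do not obtain flows that are smooth in all of ℝ³. That form of the conjecture remains open.

### Method

The core turns about $\varepsilon^{-2}/|\log\varepsilon|$ times during $[0,T]$, far beyond the range of local existence theory. We write (2) as a Hamiltonian system with a constant symplectic form. In suitable norms the Hessian is smooth uniformly in ε and coercive up to finitely many modes. The binormal law makes the gradient at the origin small. We switch this gradient on slowly during $[-t_0,0]$ and estimate space-time derivatives. No high-order approximate solution is needed.

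Several ingredients are classical: the Hamiltonian structure of interfaces [3, 23], the linear theory of swirling capillary columns [21], Kreiss's principle of bounded time derivatives [19], and the preparation of data by slow ramping [22]. Coercivity up to translation modes is also used in [9].

**Notation.** Constants in $\lesssim$ and $O(\cdot)$ are independent of ε. In ℝ² we write $y^\perp=(-y_2,y_1)$, $y\wedge\tilde y=y^\perp\cdot\tilde y$, $y=re_r$, $e_r=(\cos\theta,\sin\theta)$ and $e_\theta=e_r^\perp$. The torus $\mathbb T^2$ has coordinates $(s,\theta)$, frequencies $(k,m)$ and orientation $d\theta\wedge ds$. A bar denotes the θ-average, and $\langle k\rangle=(1+k^2)^{1/2}$.

## 2. Hamiltonian formulation

### 2.1 A volume-preserving chart

Choose a smooth orthonormal frame with $e_1\times e_2=\partial_s\gamma$ such that the push-off of γ along $e_1$ has linking number zero with γ. Put $\kappa_j=\partial_s^2\gamma\cdot e_j$. Let $\Theta(x)$ be the smooth solution of $\Theta^2(1-\frac23x\Theta)=1$ with $\Theta(0)=1$. For a small fixed $\delta\le1$ and $|y|\le3\delta$, set
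$$F_t(y,s)=\gamma+\Theta(\kappa\cdot y)(y_1e_1+y_2e_2).$$
With $x=\kappa\cdot y$, the Jacobian is $\Theta(\Theta+x\Theta')(1-x\Theta)=1$.

Let $A_0=DF^{-1}DF^{-T}$ and $b=DF^{-1}\partial_tF=(b^y,b^s)$. We have $|\partial_sF|^2=1-2\kappa\cdot y+O(r^2)$ and $\det A_0=1$. Together with (1), this gives
$$A_0=I+O(r),\qquad A_0^{11}+A_0^{22}=2-2\kappa\cdot y+O(r^2),\qquad b(0,s)=(\kappa^\perp,0).\tag{3}$$
The field $b$ is divergence free on a solid torus. Hence $\iota_b(dy_1\wedge dy_2\wedge ds)=d\beta$ for a one-form β that is smooth in $(t,y,s)$.

### 2.2 The unknowns

We describe the surface $X$, and the jump ψ of the potential of $\rho u$, by
$$X=F_t(Y,s),\qquad Y=\zeta(s)+\varepsilon W,\qquad W=he_r,\qquad h=\sqrt{1+2a(s,\theta)},$$
$$\psi=\theta+f,\qquad f=g(s,\theta)+f_1(s)\cdot e_r.$$
The functions $a$ and $g$ have zero mean on $\mathbb T^2$ and no harmonics $m=\pm1$. The enclosed volume is then $\pi\varepsilon^2L$.

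We replace $f_1$ by the variable $p=\overline{\psi_\theta W}$, that is,
$$p=\overline W-\overline{(g-\bar g)W_\theta}+\overline{(f_1\cdot e_\theta)W}.\tag{4}$$
For small $a$ this is an invertible $2\times2$ linear system for $f_1$. Its linearization at the origin is $f_1=2p^\perp$. Our unknown is $z=(\zeta,a,p,g)$.

Define $\mathcal H=K+\mathcal S-\lambda M$, where
$$K=\min\Big\{\tfrac12\int\rho^{-1}|\mathbf m|^2:\ \operatorname{curl}\mathbf m=(n\times\nabla_S\psi)\,\delta_S\Big\},$$
$$\mathcal S=\frac\sigma\varepsilon|S|,\qquad M=\int_{\mathbb T^2}d\psi\wedge(Y,s)^*\beta.$$
If $\mu=0$, we require $\mathbf m=0$ inside $S$, and we give $\rho^{-1}$ the irrelevant value 1 there. The minimizer is $\mathbf m=\rho u$, with $u$ divergence free and $\int_Su\cdot n=0$. On each side $\rho u=\nabla\Phi$, with $\Phi^+$ multivalued, and $[\Phi]:=\Phi^+-\Phi^-=\psi$.

Finally, define the constant skew form
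$$\Omega(z,\tilde z)=2\pi\int(\zeta\wedge\tilde\zeta+\varepsilon p\wedge\tilde\zeta+\varepsilon\zeta\wedge\tilde p)\,ds+\varepsilon^2\iint(g\tilde a-a\tilde g)\,d\theta\,ds.$$

**Lemma 3.** *A small, sufficiently regular solution of*
$$\lambda\,\Omega(\partial_tz,w)=D\mathcal H(t,z)[w]\quad\text{for all }w\tag{5}$$
*gives a classical solution of (2).*

*Proof.* Regularity of Φ follows from elliptic regularity for the transmission or Dirichlet problem, differentiated in time. Let a dot denote the variation in the direction $w$. Put $\mathbf X=(\psi,X)$ and
$$\mathcal D=\iint\det(\mathbf X_t,\dot{\mathbf X},\mathbf X_\theta,\mathbf X_s)\,d\theta\,ds.$$

We have $X_t=DF((Y_t,0)+b)$ and $\det DF=1$. The part of $\mathcal D$ containing $b$ is the integral of $-d\psi\wedge d\beta=d(d\psi\wedge\beta)$ evaluated on the last three vectors. By Cartan's formula it equals $\dot M$. The remaining part is
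$$\iint\big(\psi_t\,\dot Y\wedge Y_\theta-\dot\psi\,Y_t\wedge Y_\theta+\psi_\theta\,Y_t\wedge\dot Y\big).$$
Use the identities
$$\dot Y\wedge Y_\theta=\varepsilon\dot\zeta\wedge W_\theta+\varepsilon^2\dot a,\qquad\overline{\dot\psi W_\theta-\psi_\theta\dot W}=-\dot p,$$
and their analogues for $\partial_t$. Since $a$ has no first harmonics, this part equals $\Omega(z_t,w)$. Thus (5) says that $\dot K+\dot{\mathcal S}=\lambda\mathcal D$.

Now subtract from the first row of the determinant the other three rows, weighted by the components of $[\nabla\Phi]$. The first row becomes $([\Phi_t],[\dot\Phi],0,0)$, with Eulerian derivatives. Hence
$$\mathcal D=\int_S\big([\Phi_t]\,\dot X\cdot n-[\dot\Phi]V_n\big).$$
Hadamard's formula gives
$$\dot K+\dot{\mathcal S}=\int_S\Big(-(u\cdot n)[\dot\Phi]+\big(\tfrac\sigma\varepsilon H-\tfrac12[\rho|u|^2]\big)\dot X\cdot n\Big).$$
Set $P=-\lambda\Phi_t-\frac12\rho|u|^2$. Then the momentum equation holds, and (5) reads
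$$\int_S\Big((\lambda V_n-u\cdot n)[\dot\Phi]+\big(\tfrac\sigma\varepsilon H+[P]\big)\dot X\cdot n\Big)=0.$$

Varying $(p,g)$ makes $[\dot\Phi]=\dot f$ an arbitrary function of zero mean. Both $V_n$ and $u\cdot n$ have zero integral, so $u\cdot n=\lambda V_n$. Varying $(\zeta,a)$ makes $\dot X\cdot n\,dS=(\dot Y\wedge Y_\theta)\,d\theta\,ds$ an arbitrary density of zero integral. So $\frac\sigma\varepsilon H+[P]$ depends only on $t$, and we absorb it into $P^-$. ∎

### 2.3 Norms

Put $\eta=\lambda^{-1/2}$ and $\ell_k=\log(2+1/(\varepsilon\langle k\rangle))$. Treating $\langle k\rangle\le\varepsilon^{-1/2}$ and $\langle k\rangle>\varepsilon^{-1/2}$ separately gives
$$(\varepsilon+\langle k\rangle^{-1})^{1/2}\lesssim\eta^2\ell_k.\tag{6}$$

Let $f$ have zero mean on $\{r=\varepsilon\}\cong\mathbb T^2$. Let $f^{\rm in}$ and $f^{\rm out}$ be its harmonic extensions, for the flat metric $dy^2+ds^2$, to the core $\{r<\varepsilon\}$ and to $\{\varepsilon<r<\delta\}$, with $f^{\rm out}=0$ at $r=\delta$. Set
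$$\mathcal Ef=-1_{r<\varepsilon}\,df^{\rm in}\quad(\mu>0),\qquad\mathcal Ef=1_{\varepsilon<r<\delta}\,df^{\rm out}\quad(\mu=0).$$
Separation of variables gives $\|\mathcal Ef\|_{L^2}^2=\sum N_{km}|f_{km}|^2$, where
$$\frac{m^2+\varepsilon^2k^2}{1+|m|+\varepsilon|k|}\lesssim N_{km}\lesssim1+|m|+\varepsilon|k|.\tag{7}$$
Indeed, after scaling by ε, the left side is comparable to the least Dirichlet energy of an extension of the mode to the core. The same holds for an extension to $\{\varepsilon<r<2\varepsilon\}$ with free outer values. The right side bounds the least energy of an extension vanishing at $r=2\varepsilon$.

Let $E$ be the Hilbert space with norm
$$\|z\|^2=\sum\langle k\rangle^2\ell_k|\zeta_k|^2+\|(a,a_\theta,\varepsilon a_s)\|_{L^2}^2+\sum\langle\varepsilon k\rangle|p_k|^2+\|\mathcal Eg\|_{L^2}^2.$$
We write $q=(\zeta,a)$ and $\|q\|=\|(\zeta,a,0,0)\|$. By (6),
$$\|\zeta\|_{H^1}+\lambda^{1/2}\|\zeta\|_{H^{3/4}}\lesssim\|q\|.\tag{8}$$

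For $\omega\in\mathbb R^2$, let $\tau_\omega$ translate $(s,\theta)$ by ω and rotate the vectors ζ and $p$ through the angle $-\omega_2$. This action is unitary and preserves Ω. Define the spaces $E^j$ by
$$\|z\|_j^2=\sum_{|\mathbf i|\le j}\|\partial_\omega^{\mathbf i}\tau_\omega z\|^2.$$

For $\mathbf t=(t,\omega)$ with $|\omega|\le1$, put $\mathcal H(\mathbf t,z)=\mathcal H(t,\tau_{-\omega}z)$. This is exactly the Hamiltonian obtained by shifting the origin of arclength and rotating the frame, that is, from the chart $F_{\mathbf t}(y,s)=F_t(R_{\omega_2}y,s+\omega_1)$. Thus ω, like $t$, is a smooth parameter of the chart, and (3) holds for every $\mathbf t$.

Let $\mathcal B$ be a ball of small fixed radius about $0$ in $E^4$. We call a Banach-valued function of $(\mathbf t,z)$, $z\in\mathcal B$, *uniformly smooth* if it is smooth and its derivatives of each order $\ge0$ are bounded independently of ε.

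**Proposition 4.** *For small ε the following hold.*

**(H1)** *$D^2\mathcal H$ is uniformly smooth with values in the bounded bilinear forms on $E$.*

**(H2)** *$|\partial_{\mathbf t}^{\mathbf i}D\mathcal H(\mathbf t,0)[w]|\le C_{\mathbf i}\,\eta\|w\|$ for every multi-index $\mathbf i$.*

**(H3)** *There are $k_0,c>0$, independent of ε, such that $D^2\mathcal H(\mathbf t,0)[w,w]\ge c\|w\|^2$ whenever $w=(\zeta,a,p,g)$ has $\zeta_k=0$ for $|k|\le k_0$.*

We prove this in Sections 4–6. First we use it to solve (5).

## 3. Existence on the whole time interval

**Proposition 5.** *For every $N\ge9$ and all small ε, equation (5) has a solution on $[0,T]$ with $\sum_{j\le N}\|\partial_t^jz\|_{N-j}\lesssim\eta$.*

*Proof.* **Step 1: a Gårding inequality.** For $w=(\zeta,a,p,g)$, let $\mathsf c(w)$ be the projection of $\zeta+\varepsilon p$ onto the frequencies $|k|\le k_0$. Then
$$\lambda^{1/2}\|\mathsf c(w)\|_{L^2}+\|(\mathsf c(w)^\perp,0,0,0)\|\lesssim\|w\|.$$
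The low-frequency part of ζ has squared $E$-norm $\lesssim\lambda\|\mathsf c(w)\|_{L^2}^2+\lambda\varepsilon^2\|w\|^2$. Split off this part and apply (H3) and (H1). For $\|z\|_4$ below a fixed constant we obtain
$$D^2\mathcal H(\mathbf t,z)[w,w]+C_0\lambda\|\mathsf c(w)\|_{L^2}^2\ge c_0\|w\|^2.\tag{9}$$

**Step 2: ramping and truncation.** Let $\vartheta(t)$ be smooth, equal to $0$ near $-t_0$ and to $1$ for $t\ge0$. Set
$$\tilde{\mathcal H}(\mathbf t,z)=\mathcal H(\mathbf t,z)-(1-\vartheta(t))\,D\mathcal H(\mathbf t,0)[z].$$
Restrict (5), with $\tilde{\mathcal H}$ in place of $\mathcal H$, to trigonometric polynomials of a fixed large degree. This finite-dimensional space is invariant under $\tau_\omega$, and Ω is nondegenerate on it. Solve the resulting ODE with $z(-t_0)=0$. The solution vanishes identically near $-t_0$. All constants below are independent of the degree.

**Step 3: the differentiated equations.** Put
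$$z_{\mathbf i}=\partial_{\mathbf t}^{\mathbf i}(\tau_\omega z(t))\big|_{\omega=0},\qquad\mathcal N_j=\sum_{|\mathbf i|\le j}\|z_{\mathbf i}\|,\qquad\mathcal N_{-1}=0.$$
We work on an interval on which $\mathcal N_N$ is below a small fixed constant. The function $\tau_\omega z$ solves the equation with parameter $\mathbf t$. Differentiating gives, for $1\le|\mathbf i|\le N$,
$$\lambda\Omega(\partial_tz_{\mathbf i},w)=Q[z_{\mathbf i},w]+\mathcal R_{\mathbf i}[w],\qquad Q=D^2\mathcal H(t,z(t)).\tag{10}$$
Here $\mathcal R_{\mathbf i}[w]$ is a sum of terms
$$\partial_{\mathbf t}^{\mathbf i_0}D^{j+1}\tilde{\mathcal H}\,[z_{\mathbf i_1},\dots,z_{\mathbf i_j},w],\qquad\mathbf i_0+\dots+\mathbf i_j=\mathbf i,\qquad1\le|\mathbf i_1|,\dots,|\mathbf i_j|<|\mathbf i|.$$

The term with $j=0$ is $O((\eta+\|z\|)\|w\|)$ by (H1) and (H2). In the other terms, and in the time derivatives of all terms, we measure $w$ and the factor of highest order in $E$. Each remaining factor has order at most $(N+1)/2\le N-4$, so it is bounded in $E^4$. Thus (H1) and (H2) give
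$$\|\mathcal R_{\mathbf i}\|_{E^*}\lesssim\eta+\mathcal N_{|\mathbf i|-1},\qquad\|\tfrac d{dt}\mathcal R_{\mathbf i}\|_{E^*}\lesssim\eta+\mathcal N_N,\qquad\|\tfrac d{dt}Q\|\lesssim1.$$

**Step 4: the energies.** Define
$$\mathsf e_0=\tilde{\mathcal H}(t,z)-\tilde{\mathcal H}(t,0)+C_0\lambda\|\mathsf c(z)\|_{L^2}^2,$$
$$\mathsf e_{\mathbf i}=\tfrac12Q[z_{\mathbf i},z_{\mathbf i}]+\mathcal R_{\mathbf i}[z_{\mathbf i}]+C_0\lambda\|\mathsf c(z_{\mathbf i})\|_{L^2}^2\qquad(\mathbf i\ne0).$$
Taking $w=\partial_tz_{\mathbf i}$ in (10) makes the left side vanish. So the derivative of the first two terms of $\mathsf e_{\mathbf i}$ is
$$\tfrac12(\tfrac d{dt}Q)[z_{\mathbf i},z_{\mathbf i}]+(\tfrac d{dt}\mathcal R_{\mathbf i})[z_{\mathbf i}].$$
Taking $w=(\mathsf c(z_{\mathbf i})^\perp,0,0,0)$ makes the left side equal to $\pi\lambda\frac d{dt}\|\mathsf c(z_{\mathbf i})\|_{L^2}^2$, which controls the third term.

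For $\mathbf i=0$ we use the same two tests in the undifferentiated equation, together with
$$|\partial_t\tilde{\mathcal H}(t,z)-\partial_t\tilde{\mathcal H}(t,0)|\lesssim\eta\|z\|+\|z\|^2.$$
In all cases, using (9) for the lower bound,
$$\tfrac d{dt}\mathsf e_{\mathbf i}\lesssim\eta^2+\mathcal N_N^2,\qquad\mathsf e_{\mathbf i}\ge\tfrac{c_0}4\|z_{\mathbf i}\|^2-C(\eta^2+\mathcal N_{|\mathbf i|-1}^2),\qquad\mathsf e_{\mathbf i}(-t_0)=0.$$
Induction on $|\mathbf i|$ gives $\mathcal N_N^2(t)\lesssim\eta^2+\int_{-t_0}^t\mathcal N_N^2$. By Gronwall's inequality, $\mathcal N_N\lesssim\eta$. For small ε this improves the smallness assumption, so the solution exists up to time $T$.

**Step 5: the limit.** Fix ε and let the degree tend to infinity. The embeddings $E^{j+1}\subset E^j$ are compact, so a subsequence converges in $C^1([-t_0,T];E^{N-2})$. The limit satisfies the same bounds. It solves (5) on $[0,T]$, where $\tilde{\mathcal H}=\mathcal H$. ∎

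## 4. Uniform smoothness

From now on, dots denote derivatives with respect to $z$ in a direction $w$.

### 4.1 A fixed domain

Identify $\{r\le3\delta\}$ with a subset of ℝ³ through the chart at time zero. Fix a cutoff $\chi_0(r)$ equal to 1 for $r\le\delta$ and to 0 for $r\ge2\delta$. *Tangential derivatives* are derivatives along $\chi_0\partial_s$ and $\chi_0\partial_\theta$.

By isotopy extension, $F_t$ extends to a smooth family of diffeomorphisms of ℝ³ equal to the identity outside a compact set. Composing with the flows of the two tangential fields extends $F_{\mathbf t}$ from $\{r\le\delta\}$. Globally we put $A_0=\det(DF)DF^{-1}DF^{-T}$.

There is a closed one-form α, smooth off the axis and of bounded support, that equals $d\theta$ for $0<r<2\delta$. Indeed, the Biot–Savart form of the axis has the same periods as $d\theta$ in the tube, by the choice of frame. It is also exact near infinity. We obtain α by subtracting the differential of a suitable function. Put
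$$\alpha_\varepsilon=1_{r>\varepsilon}\alpha,\qquad B=\chi_0e_\theta/r,\qquad B_\varepsilon=1_{r>\varepsilon}B.$$

Let $\mathcal G$ be the space of gradients in $L^2(\mathbb R^3)$. If $\mu=0$, keep only those vanishing in the core. Integration in θ shows that $B_\varepsilon$ is orthogonal to $\mathcal G$ and to every $\mathcal Ef$. Moreover,
$$\|\mathcal Ef\|_{L^2}\lesssim\|V\|_{L^2}\quad\text{for all }V\in\mathcal Ef+\mathcal G.\tag{11}$$
For $\mu>0$, apply the comparison following (7) to the two traces of the potential of $V$, whose difference is $f$. For $\mu=0$, subtract the $\mathbb T^2$-average from the outer potential and cut it off near $r=\delta$. Then use Poincaré's inequality on $\mathbb T^2$ and Dirichlet's principle.

Choose a smooth $0\le\chi\le1$ equal to 1 on $(-\infty,\frac14]$ and to 0 on $[\frac12,\infty)$. Choose $\chi_1\in C_c^\infty(\frac12,2)$ with $\chi_1(1)=1$. Define
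$$Z(r,s)=\sum_k\chi\big(\langle k\rangle(r-\varepsilon)/\delta\big)\zeta_ke^{iks},$$
$$\Psi(y,s)=\big(y+Z+\varepsilon\chi_1(r/\varepsilon)(h-1)e_r,\ s\big).$$
The map Ψ sends $\{r=\varepsilon\}$ to the surface $(Y,s)$ and is the identity for $r\ge\delta$. It is controlled by the following linear function of $q$:
$$J[q]=\big(Z,\ Z_r,\ Z_s,\ 1_{\varepsilon/2<r<2\varepsilon}(a,a_\theta,\varepsilon a_s)\big).$$
The $k$-th mode of $Z$ is supported in $r<\varepsilon+\delta/\langle k\rangle$. Plancherel's theorem and (6) therefore give
$$\|J(r,\cdot)\|_{L^2(\mathbb T^2)}\lesssim\min(1,\eta r^{-1/4})\|q\|,\qquad\|J/r\|_{L^2(r>\varepsilon)}\lesssim\|q\|.\tag{12}$$

By Sobolev embedding on $\mathbb T^2$, $J$ and two of its tangential derivatives are bounded pointwise by $C\|q\|_4$. In particular Ψ is a diffeomorphism for $z\in\mathcal B$. The matrix
$$A=\det(D\Psi)\,D\Psi^{-1}(A_0\circ\Psi)\,D\Psi^{-T}$$
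is uniformly elliptic. It is a pointwise smooth function of $J$, with uniformly bounded derivatives in $(\mathbf t,s,\theta,J)$. Changing variables,
$$K=\min\Big\{\tfrac12\int\rho^{-1}A(U,U):\ U\in\alpha_\varepsilon+\mathcal Ef+\mathcal G\Big\}.$$

Let $\mathcal Y$ be the space of $L^2$ fields with two tangential derivatives in $L^2$. For $v^\sharp(r)=\sup_{\mathbb T^2}|v(r,\cdot)|$, Sobolev embedding gives $\int_0^\delta(v^\sharp)^2r\,dr\lesssim\|v\|_{\mathcal Y}^2$. With (12), this yields
$$\big\||J[q]|\,|v|\big\|_{L^2}\lesssim\|q\|\,\|v\|_{\mathcal Y}.\tag{13}$$

### 4.2 The kinetic energy

**Lemma 6.** *The following are uniformly smooth: the field $\mathcal Ef\in\mathcal Y$; the linear map $w\mapsto\mathcal E\dot f$ from $E$ to $L^2$; and the quadratic map $w\mapsto\ddot f_1$ from $E$ to $L^1(\mathbb T_L)$.*

*Proof.* By (4), $f_1(s)$ is a fixed smooth function of
$$(a,g-\bar g,p)(s)\in\mathfrak h:=H^1(S^1)\times L^2(S^1)\times\mathbb R^2.$$
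The $H^j(\mathbb T_L;\mathfrak h)$ norm of this triple is $\lesssim\|z\|_j$. Taking $j=4$ shows that $f_1\in H^4$ is uniformly smooth, which proves the first claim by (7). Taking $j=0$ for the direction $w$ proves the third.

Differentiating (4) shows that $\dot f_1(s)$ is the pairing of $(\dot a,\dot g-\bar{\dot g},\dot p)(s)$, in $L^2(S^1)^2\times\mathbb R^2$, with coefficients that are uniformly smooth in $C^1$. Multiplication by $C^1$ functions is uniformly bounded for the squared norm $\sum\langle\varepsilon k\rangle^j|(\cdot)_k|^2$ when $j=0$ or $2$. By interpolation the same holds for $j=1$. With (7), this proves the second claim. ∎

For a field Ξ, consider the problem
$$v\in\mathcal G,\qquad\rho^{-1}Av+\Xi\perp\mathcal G.\tag{14}$$
By Lax–Milgram, the operator $\Xi\mapsto v$ is uniformly bounded on $L^2$. The tangential flows preserve volume, the core and $\mathcal G$. Difference quotients therefore show that it is uniformly bounded on $\mathcal Y$ too. Differentiating (14) in $(\mathbf t,z)$ shows that the operator is uniformly smooth on both spaces.

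Write the minimizer as $U=\alpha_\varepsilon+v$. It is characterized by
$$v\in\mathcal Ef+\mathcal G,\qquad\Pi:=\rho^{-1}AU-B_\varepsilon\perp\mathcal G.$$
The source in this equation is
$$A\alpha_\varepsilon-B_\varepsilon=1_{r>\varepsilon}\Xi_*+(A-A_0)\alpha_\varepsilon,\qquad\Xi_*:=A_0\alpha-B.$$
By (3), $\Xi_*$ is bounded with compact support, as are all its tangential and $\mathbf t$-derivatives. By (12), $(A-A_0)\alpha_\varepsilon$ is uniformly smooth in $\mathcal Y$. Hence $v$ and Π are uniformly smooth in $\mathcal Y$.

By (12) and (13), the map $w\mapsto\dot J\otimes U$ is uniformly smooth as an operator from $E$ to $L^2$. The variation $V=\dot U$ satisfies
$$V\in\mathcal E\dot f+\mathcal G,\qquad\rho^{-1}(AV+\dot AU)\perp\mathcal G.$$
So $w\mapsto V$ has the same property. Differentiating the energy twice gives
$$\dot K=\tfrac12\int\rho^{-1}\dot A(U,U)+\int\Pi\cdot\mathcal E\dot f,\tag{15}$$
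$$\ddot K=\int\rho^{-1}\big(A(V,V)+2\dot A(U,V)+\tfrac12\ddot A(U,U)\big)+\int\Pi\cdot\mathcal E(\ddot f_1\cdot e_r).\tag{16}$$

The first integral in (16) is a quadratic form in $(V,\dot J\otimes U)$ whose coefficients are uniformly smooth in $L^\infty$. For the second, write $\ddot f_1=(1-\partial_s^2)\phi$, so that $\|\phi\|_{H^1}\lesssim\|\ddot f_1\|_{L^1}$. Integration by parts in $s$ gives
$$\Big|\int\Pi\cdot\mathcal E(\ddot f_1\cdot e_r)\Big|\lesssim\|\Pi\|_{\mathcal Y}\|\ddot f_1\|_{L^1}.\tag{17}$$
With Lemma 6, this proves (H1) for $K$.

### 4.3 The other two terms

We have
$$\mathcal S=\sigma\iint A_0(Y,s)(\mathfrak n,\mathfrak n)^{1/2}\,d\theta\,ds,\qquad\mathfrak n=(W_\theta,0)\times(\zeta_s+\varepsilon W_s,1).$$
The integrand is a smooth function of $(\zeta,\zeta_s,a,a_\theta,\varepsilon a_s)$ with uniform bounds. So $\mathcal S$ satisfies (H1).

Stokes' theorem along the homotopy $\zeta+\nu\varepsilon W$, $0\le\nu\le1$, gives $M=M_0+\varepsilon M_1$, where
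$$M_0=2\pi\oint_{(\zeta(s),s)}\beta,\qquad M_1=\int_0^1\!\!\iint\Big(\psi_\theta\,(b^y-b^s\zeta_s)\wedge W-\nu\varepsilon\psi_s\,b^sh^2\Big)d\theta\,ds\,d\nu.$$
Here $b$ is evaluated at $(\zeta+\nu\varepsilon W,s)$.

The form $\ddot M_0$ is an integral of products $\dot\zeta\otimes\dot\zeta$ and $\dot\zeta\otimes\dot\zeta_s$, with coefficients uniformly smooth in $C^1$. It is therefore bounded on $H^{1/2}$:
$$|\ddot M_0|\lesssim\|\dot\zeta\|_{H^{1/2}}^2.\tag{18}$$
The same bound holds for its derivatives in $(\mathbf t,z)$. By (8), $\lambda M_0$ satisfies (H1).

Write $M_1=\iint(\psi_\theta P_1+\varepsilon\psi_sP_2)$. Here $P_1$ depends pointwise on $(\zeta,\zeta_s,a)$, and $P_2$ on $(\zeta,a)$. Its variations contain three kinds of terms.

- When ψ is not varied, we use that $\psi_\theta$ and $\varepsilon\psi_s$ are bounded, by (7).
- The terms containing $\dot f$ are controlled by (7), which gives
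$$\Big|\iint\dot f_\theta\,\phi\Big|\lesssim\|\mathcal E\dot f\|_{L^2}\|\phi_\theta\|_{L^2},\qquad\Big|\iint\varepsilon\dot f_s\,\phi\Big|\lesssim\|\mathcal E\dot f\|_{L^2}\|(\phi,\phi_\theta,\varepsilon\phi_s)\|_{L^2}.$$
We apply the first bound to $P_1,\dot P_1$ and the second to $P_2,\dot P_2$.
- The terms containing $\ddot f$ are $O(\|\ddot f_1\|_{L^1})$ after integration by parts.

Thus $DM_1$ and $D^2M_1$ are uniformly smooth as forms on $E$. Since $\lambda\varepsilon\lesssim\eta$, the term $\lambda\varepsilon M_1$ contributes only $O(\eta)$ to each estimate of Proposition 4. This completes the proof of (H1).

## 5. The gradient at the origin

In this section and the next, $z=0$, $w=(\zeta,a,p,g)$, $q=(\zeta,a)$ and $J=J[q]$.

**Lemma 7.** *At $z=0$,*
$$\big\||J||v|\big\|_{L^2}+\int|J||\alpha_\varepsilon||v|\lesssim\eta\|q\|,$$
$$\Big|\int\Pi\cdot\mathcal E\dot f\Big|\lesssim\eta\|w\|,\qquad\Big|\int\Pi\cdot\mathcal E(\ddot f_1\cdot e_r)\Big|\lesssim\eta\|w\|^2.$$
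*The same bounds hold for all $\mathbf t$-derivatives of $v$ and Π.*

*Proof.* Let $\phi_*\in\dot H^1(\mathbb R^3)$ solve $\operatorname{div}(A_0\,d\phi_*+\Xi_*)=0$. Put $v_*=d\phi_*$ and $\Pi_*=A_0v_*+\Xi_*$. These fields do not depend on ε.

Differentiate the equation and use interior $W^{1,4}$ estimates inductively. All tangential and $\mathbf t$-derivatives of $\phi_*$ then lie in $\dot H^1\cap W^{1,4}_{\rm loc}$, and hence in $L^\infty_{\rm loc}$. In particular $v_*^\sharp\in L^4((0,\delta),r\,dr)$.

Let $\chi_\varepsilon$ vanish for $r\le\varepsilon$, equal 1 for $r\ge\sqrt\varepsilon$, and be linear in $\log r$ in between. Then $\|d\chi_\varepsilon\|_{L^2}\lesssim\eta$. The field $\tilde v=d(\chi_\varepsilon\phi_*)$ belongs to $\mathcal G$ and satisfies
$$\|\tilde v-v_*\|_{\mathcal Y}\lesssim\eta+\varepsilon^{1/4}\lesssim\eta.$$
The difference $v-\tilde v$ solves (14) with source $A_0(\tilde v-v_*)-1_{r<\varepsilon}\Xi_*$. Consequently
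$$\|v-v_*\|_{\mathcal Y}+\|\Pi-\Pi_*\|_{\mathcal Y}+\|1_{r<\varepsilon}\Pi_*\|_{\mathcal Y}\lesssim\eta,\tag{19}$$
and likewise for $\mathbf t$-derivatives.

For $v-v_*$, the first assertion follows from (12), (13) and (19). For $v_*$, it follows from (12) and the bounds
$$\int_0^\delta r^{-1/2}(v_*^\sharp)^2\,r\,dr<\infty,\qquad\int_0^\delta r^{-5/4}v_*^\sharp\,r\,dr<\infty,$$
which hold by Hölder's inequality.

Since $\Pi_*$ is orthogonal to all gradients, in both cases $\mu>0$ and $\mu=0$ we have
$$\int\Pi\cdot\mathcal Ef=\int(\Pi-\Pi_*)\cdot\mathcal Ef-\int_{r<\varepsilon}\Pi_*\cdot df^{\rm in}.$$
Also $\|df^{\rm in}\|_{L^2}\lesssim\|\mathcal Ef\|_{L^2}$. The other two assertions now follow from (19) and the argument for (17). ∎

**Proof of (H2).** A superscript ♭ will mean that $A_0$ is replaced by $I$. The linearized displacement of Ψ is $Z+\varepsilon\chi_1ae_r$. Since $A_0=I+O(r)$,
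$$\begin{aligned}\dot A&=\dot A^\flat+Z\cdot\nabla_yA_0(0,s)+O(r|J|),\\\ddot A&=\ddot A^\flat+O\big((|Z|+r|J|)|J|\big).\end{aligned}\tag{20}$$

By (15) and Lemma 7,
$$\dot K=\tfrac12\int\dot A(\alpha_\varepsilon,\alpha_\varepsilon)+O(\eta\|w\|).$$
The error in the first line of (20) contributes $O(\int|J|/r)=O(\eta\|q\|)$, by (12). The contribution of $\dot A^\flat$ is a linear functional of $q$ invariant under all $\tau_\omega$. It vanishes, because $\tau_\omega q$ has average zero in ω.

By (3), the θ-average of $(Z\cdot\nabla_yA_0)(d\theta,d\theta)$ is $-\kappa\cdot Z/r^2$. Moreover,
$$\int_\varepsilon^\delta\chi\big(\langle k\rangle(r-\varepsilon)/\delta\big)\frac{dr}r=2\lambda+O(1+\log\langle k\rangle).$$
Since κ is smooth and $\|\zeta\|_{L^2}\lesssim\eta\|q\|$, we conclude that
$$\dot K=-2\pi\lambda\int\kappa\cdot\zeta\,ds+O(\eta\|w\|).\tag{21}$$

On the other hand, the binormal law, in the form of the last identity of (3), gives
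$$\dot M_0=2\pi\int\kappa^\perp\wedge\zeta\,ds=-2\pi\int\kappa\cdot\zeta\,ds.$$
The large terms in $\dot K-\lambda\dot M_0$ therefore cancel.

Finally, $\dot{\mathcal S}^\flat=0$ by the same invariance. The integrand of $\mathcal S-\mathcal S^\flat$ is a smooth multiple of $Y=\zeta+\varepsilon W$. Its first and second variations at $0$ are therefore $O(\eta\|q\|)$ and $O(\eta\|q\|^2)$.

All these estimates persist under $\mathbf t$-differentiation. Indeed, the flat terms do not depend on $\mathbf t$, the expansions (3) are smooth in $\mathbf t$, and Lemma 7 includes derivatives. This proves (H2). ∎

## 6. Coercivity

Suppose that $\zeta_k=0$ for $|k|\le k_0$, where $k_0\ge1$. Put $d=\delta/k_0$ and $R=d/\varepsilon$, and take $\varepsilon<d/2$. The deformation in the direction $w$ is then supported in $\{r<d\}$. Implicit constants in this section do not depend on $k_0$.

### 6.1 Reduction to a straight tube

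Let $K^\flat(q)$ be the least flat kinetic energy of $d\theta$ plus a gradient in the region $\Psi(\{\varepsilon<r<d\})$, with no boundary conditions imposed. Here $d\theta$ is transported by Ψ. The minimizer is tangent to both boundary components, and equals $d\theta$ at $q=0$. The second variation is
$$\ddot K^\flat=\min_{V=d\phi}\int_{\varepsilon<r<d}\big(|V|^2+2\dot A^\flat(d\theta,V)+\tfrac12\ddot A^\flat(d\theta,d\theta)\big).$$

We compare this with (16) in three steps.

1. By Lemma 7, we may drop the last integral and replace $U$ by $\alpha_\varepsilon$, with error $O(\eta\|w\|^2)$.
2. We discard the nonnegative term $\rho^{-1}A_0(V,V)$ outside the shell $\{\varepsilon<r<d\}$. Inside it we use $A_0\ge(1-Cd)I$ and $\|V\|_{L^2}\lesssim\|w\|$.
3. We replace $\dot A,\ddot A$ by their flat versions, using (20). By (8) and (12),
$$\|(|Z|+r|J|)/r\|_{L^2(r>\varepsilon)}\lesssim\lambda^{1/2}\|\zeta\|_{L^2}+\eta\|q\|\lesssim(k_0^{-3/4}+\eta)\|q\|.$$

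Also, (18) and (8) give $\lambda|\ddot M_0|\lesssim k_0^{-1/2}\|q\|^2$. Therefore
$$\ddot{\mathcal H}\ge Q^\flat(q)-C(\eta+k_0^{-1/2})\|w\|^2,\qquad Q^\flat:=\ddot K^\flat+\ddot{\mathcal S}^\flat.$$

### 6.2 The straight tube

Let $\mathfrak a=a+\varepsilon^{-1}\zeta\cdot e_r$ be the normal displacement in units of ε. Define
$$n_m(\xi)=\min_{\phi(1)=1}\int_1^R\Big(\phi'^2+\big(\tfrac{m^2}{x^2}+\xi^2\big)\phi^2\Big)x\,dx.$$
We claim that
$$Q^\flat(q)=2\pi L\sum_{(k,m)\ne0}\Big(1-\frac{m^2}{n_m(\varepsilon k)}+\sigma(m^2+\varepsilon^2k^2-1)\Big)|\mathfrak a_{km}|^2.\tag{22}$$

By Hadamard's formula, the first variation of $K^\flat+\mathcal S^\flat$ at any nearby surface is
$$\iint\mathfrak p\,(\dot a+\varepsilon^{-1}\dot\zeta\wedge W_\theta)\,d\theta\,ds,\qquad\mathfrak p=\sigma\varepsilon H-\tfrac12\varepsilon^2|u|^2,$$
where $u$ is the minimizing field. On the cylinder $\mathfrak p$ is constant, and the second factor has integral zero for every surface. Hence $Q^\flat=\iint\dot{\mathfrak p}\,\mathfrak a$.

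Scale lengths by ε and consider one Fourier mode, with $\xi=\varepsilon k$. The curvature varies by $(m^2+\xi^2-1)\mathfrak a$. Tangency of the field gives $\phi_x=\mathfrak a_\theta$ at $x=1$ for the perturbation φ of the potential. Thus $\phi=-im\mathfrak a/n_m$ there, and $\frac12|u|^2$ varies by
$$-\mathfrak a+\phi_\theta=(-1+m^2/n_m)\,\mathfrak a.$$
This proves (22). We now bound its coefficients from below.

**Case $m=0$.** The coefficient is $1-\sigma+\sigma\xi^2\gtrsim1+\xi^2$, since $\sigma<1$.

**Case $|m|\ge2$.** We have $n_m(\xi)\ge n_m(0)=|m|\tanh(|m|\log R)$. So the coefficient is at least
$$(|m|-1)\big(\sigma(|m|+1)-1\big)+\sigma\xi^2-C|m|R^{-4}.$$
Since $\sigma>\frac13$, this is $\gtrsim m^2+\xi^2$ for large $R$.

**Case $|m|=1$.** Here $|k|>k_0$, so $R|\xi|\ge\delta$. The function $\phi_0=e^{-|\xi|(x-1)}/x$ satisfies
$$\phi_0''+\frac{\phi_0'}x-\Big(\frac1{x^2}+\xi^2\Big)\phi_0=\frac{|\xi|}x\phi_0\ge0,\qquad\phi_0(1)=1,\qquad\phi_0'(R)<0.$$
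By the maximum principle, the minimizer defining $n_1(\xi)$ is at least $\phi_0$. For $|\xi|\le1$ it follows that
$$n_1(\xi)\ge n_1(0)+\xi^2\int_1^Re^{-2|\xi|(x-1)}\frac{dx}x\ge1-2R^{-2}+c\,\xi^2\ell_k.$$
Hence the coefficient $1-1/n_1+\sigma\xi^2$ is at least $c'\xi^2\ell_k-CR^{-2}$. For $|\xi|\ge1$ the same bound follows from the term $\sigma\xi^2$, since then $\ell_k\le\log3$.

Summing over the modes gives
$$Q^\flat(q)\ge2c_1\|q\|^2-Cd^{-2}\|\zeta\|_{L^2}^2,$$
with $c_1>0$ independent of $k_0$. By (8), $Q^\flat(q)\ge c_1\|q\|^2$ once ε is small in terms of $k_0$.

### 6.3 Proof of (H3)

We have shown that
$$\ddot{\mathcal H}\ge c_1\|q\|^2-C(\eta+k_0^{-1/2})\|w\|^2.$$
We can also keep the positive term in (16) and use Cauchy–Schwarz on the cross term. Since $\dot f=g+2p^\perp\cdot e_r$, estimates (11) and (7) then give
$$\ddot{\mathcal H}\ge c\|V\|_{L^2}^2-C\|q\|^2-C\eta\|w\|^2\ge c_2\|(0,0,p,g)\|^2-C\|q\|^2-C\eta\|w\|^2.$$
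Add a small fixed multiple of the second inequality to the first. Choose $k_0$ large, and then ε small. This proves (H3) and completes the proof of Proposition 4. ∎

## 7. Proof of Theorem 1

Apply Proposition 5 with $N$ large in terms of $l$, and then Lemma 3. By (7), (8) and Sobolev embedding,
$$\|\zeta\|_{C^l}\lesssim\eta^2,\qquad\|(a,f_\theta,\varepsilon f_s)\|_{C^l}\lesssim\eta,$$
where the norms include time derivatives. Set $\gamma_\varepsilon(t,s)=F_t(\zeta(t,s),s)$. Assertions 1 and 2 follow by Taylor expansion of $F_t$.

For a test field φ,
$$\langle\operatorname{curl}(\rho u),\phi\rangle=\int_{\mathbb T^2}d\psi\wedge X^*(\phi\cdot dx).$$
Replacing $X$ by $\gamma_\varepsilon$ turns the right side into $2\pi\oint_{\gamma_\varepsilon}\phi\cdot dx$. By Stokes' theorem along the linear homotopy, the difference is at most
$$C\varepsilon\|\operatorname{curl}\phi\|_\infty\iint(|\psi_\theta|+\varepsilon|\psi_s|)\lesssim\varepsilon\|\operatorname{curl}\phi\|_\infty.$$

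At $z=0$ we have $\|v\|_{L^2}\lesssim1$ and $\int A_0(\alpha_\varepsilon,v)=\int_{r>\varepsilon}\Xi_*\cdot v=O(1)$. Hence
$$K(t,0)=\tfrac12\int A_0(\alpha_\varepsilon,\alpha_\varepsilon)+O(1)=\pi L|\log\varepsilon|+O(1).$$
By (21) and the bound on $D^2K$,
$$|K(t,z)-K(t,0)|\lesssim\lambda\|\zeta\|_{L^2}+\eta^2\lesssim1.$$
This proves assertion 3. ∎

We record one more estimate. The map $F_t\circ\Psi$ is uniformly bi-Lipschitz and sends the axis to $\gamma_\varepsilon$. Also $U=\alpha_\varepsilon+O_{L^2}(1)$. Therefore
$$\int_{\mathcal T(t)}\rho|u|^2\lesssim1,\qquad\mathcal T(t):=\{x:\operatorname{dist}(x,\gamma_\varepsilon(t))<3\varepsilon\}.\tag{23}$$

## 8. Proof of Theorem 2

We write the capillary force as the divergence of a stress supported in $\mathcal T(t)$, with $L^1$ norm $O(1)$. We then realize that stress by oscillations.

We use the oscillation lemma of De Lellis and Székelyhidi [8], in the version for continuous data on an open set given in [10, 11]. We state it in terms of the Reynolds stress and with time rescaled.

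**Oscillation lemma.** *Let $\mathcal U\subset\mathbb R\times\mathbb R^3$ be bounded and open. Let $u$ and $\mathsf R$ be bounded and continuous on $\mathcal U$, with $\mathsf R$ symmetric and positive definite. Then there are $w_j,G_j\in C_c^\infty(\mathcal U)$, with $G_j$ symmetric and traceless, such that*
$$\lambda\partial_tw_j+\operatorname{div}G_j=0,\qquad\operatorname{div}w_j=0,\qquad w_j\rightharpoonup0\text{ in }L^2,$$
$$u\otimes u+\mathsf R+G_j-(u+w_j)\otimes(u+w_j)>0\text{ on }\mathcal U,\qquad\liminf\|w_j\|_{L^2}^2\ge c\int_{\mathcal U}(\operatorname{tr}\mathsf R)^2.$$
*The constant $c>0$ depends on $(u,\mathsf R)$ only through an upper bound for $|u|^2+\operatorname{tr}\mathsf R$.*

**Step 1: the capillary stress.** Take the solution of Theorem 1 with $\mu=1$, $\sigma=\frac12$ and $l\ge4$. In distributions on ℝ³ it satisfies $\operatorname{div}u=0$ and
$$\lambda\partial_tu+\operatorname{div}(u\otimes u)+\nabla P=\mathbf f,\qquad\mathbf f=-\tfrac\sigma\varepsilon Hn\,\delta_S=\tfrac\sigma\varepsilon\operatorname{div}\big((I-n\otimes n)\delta_S\big).$$

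Let φ be a nonnegative radial mollifier supported in the ball of radius ε. By Newton's theorem, the decaying solution of $\Delta\Gamma=\delta_0-\varphi$ is supported in the same ball and satisfies $|\nabla\Gamma|\lesssim|x|^{-2}$. Put $\mathbf g=\Gamma*\mathbf f$ and
$$\Sigma=\tfrac\sigma\varepsilon\,\varphi*\big((I-n\otimes n)\delta_S\big)+\nabla\mathbf g+\nabla\mathbf g^T-(\operatorname{div}\mathbf g)I.$$
Then $\operatorname{div}\Sigma=\varphi*\mathbf f+\Delta\mathbf g=\mathbf f$, and $\Sigma(t)$ is supported in $\mathcal T(t)$.

The field $\mathbf g$ is the sum of a smooth field and a single-layer potential with $C^1$ density. So Σ is bounded, and continuous off $S$. Since $|S|\lesssim\varepsilon$ and $|H|\lesssim\varepsilon^{-1}$,
$$\|\Sigma(t)\|_{L^1}\lesssim\varepsilon^{-1}|S|+\|\nabla\Gamma\|_{L^1}\,\varepsilon^{-2}|S|\lesssim1.$$

**Step 2: a subsolution of constant energy.** Define
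$$\mathsf R=1_{\mathcal T(t)}\big((|\Sigma|+\varsigma(t))I-\Sigma\big).$$
For a large constant $C_1$ independent of ε, there is a continuous function $\varsigma(t)>0$ such that
$$\int\big(|u|^2+\operatorname{tr}\mathsf R\big)\,dx=2\pi L|\log\varepsilon|+C_1\quad\text{for all }t.$$
By Theorem 1, $\int\operatorname{tr}\mathsf R\,dx\lesssim1$. For a modified pressure $\tilde P$,
$$\lambda\partial_tu+\operatorname{div}(u\otimes u+\mathsf R)+\nabla\tilde P=0.\tag{24}$$
The hypotheses of the oscillation lemma hold on
$$\mathcal U=\{(t,x):0<t<T,\ x\in\mathcal T(t)\setminus S(t)\}.$$

**Step 3: removal of the stress.** Start from $(u_1,\mathsf R_1)=(u,\mathsf R)$ and apply the lemma repeatedly. We obtain $u_{j+1}=u_j+w_j$ and stresses $\mathsf R_{j+1}$, positive on $\mathcal U$. Each step preserves (24), incompressibility and the function $|u_j|^2+\operatorname{tr}\mathsf R_j$. Using the weak convergence in the lemma, we can arrange that
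$$\|w_j\|_{L^2}^2\ge\tfrac c2\int_{\mathcal U}(\operatorname{tr}\mathsf R_j)^2,\qquad|\langle w_i,w_j\rangle|\le2^{-j}\quad(i<j).$$

The partial sums of $\sum w_j$ are uniformly bounded on $\mathcal U$. Almost orthogonality then gives $\sum\|w_j\|_{L^2}^2<\infty$, and $u_j$ converges in $L^2$ to some $v$. It also follows that $\mathsf R_j\to0$ in $L^2$. Hence $v$ is a weak solution of the Euler equations. Almost everywhere,
$$v=u\ \text{ outside }\mathcal U,\qquad|v|^2=|u|^2+\operatorname{tr}\mathsf R.$$
This proves assertions 1 and 3.

Finally, (23) and the bound on $\int\operatorname{tr}\mathsf R$ give
$$\|\operatorname{curl}(v-u)\|_F\le\|v-u\|_{L^1}\le|\mathcal T(t)|^{1/2}\|v-u\|_{L^2(\mathcal T(t))}\lesssim\varepsilon.$$
Assertion 2 now follows from Theorem 1. ∎
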